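\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}
\def\RR{\mathbf R}\def\CC{\mathbf C}\def\ZZ{\mathbf Z}\def\QQ{\mathbf Q}
\def\EE{\mathbf E}\def\eps{\varepsilon}\def\fhi{\varphi}
\def\cC{\mathscr C}\def\cE{\mathscr E}\def\cA{\mathscr A}
\def\cB{\mathscr B}\def\cV{\mathscr V}\def\cW{\mathscr W}
\def\fe{\mathfrak e}\def\fh{\mathfrak h}\def\fc{\mathfrak c}
\def\fj{\mathfrak j}\def\fn{\mathfrak n}\def\fs{\mathfrak s}
\def\tA{\widetilde A}\def\hX{\widehat X}\def\hJ{\widehat J}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Ramen}{Ramen}
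\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}\def\SU{\mathrm{SU}}

\title[Product groups on manifolds]{Product groups on manifolds:\\
spectral gap and optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study volume-preserving actions of a product of $n\ge2$ groups on a closed
manifold, each factor acting ergodically. For Kazhdan factors, Furman and Monod
showed that such an action is either infinitesimally linear, in dimension at
least $3n$, or measurably isometric.

We prove the dichotomy for arbitrary countable factors acting with spectral gap,
with a smooth conjugacy in the isometric case. For Kazhdan factors, we determine
the least possible dimension: it is $8$ for $n=2$ and $8n$ for $n\ge3$. Both
results rest on the fact that the measurable centraliser of a smooth action with
spectral gap is a Lie group.
\end{abstract}
\maketitle

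\section{Introduction and Statement of the Main Results}
\subsection{Actions on Manifolds}
Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_n$, with $n\ge2$, act smoothly on a
closed connected manifold $M$ of dimension $d>0$, preserving a volume $\mu$. If
every factor is ergodic, must the action resemble an algebraic one, and how small
can $M$ be?

Furman and Monod~\cite{FM} took up these questions for factors with Kazhdan's
property~(T). They proved that either the derivative cocycle comes from unbounded
linear representations of all the factors, and $d\ge3n$, or the action is
measurably isomorphic to the left-right action of two groups on a compact group.
Their cocycle superrigidity theorem needs only a spectral gap (see~\cite{BF} for
a later version without it). Property~(T) enters in the second alternative,
through Zimmer's theorem on discrete spectrum~\cite{Z3}. They left open whether
the isomorphism is smooth. This now follows from a theorem of Lee and
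Miller~\cite{LM}: a Kazhdan group that preserves a probability measure and a
measurable Riemannian metric also preserves a smooth metric. That theorem, like
Zimmer's, uses property~(T) in an essential way.

Our first result removes every assumption on the groups.

\begin{mthm}\label{T:A}
Let $\Gamma_1,\dots,\Gamma_n$ be countable groups, each acting on $(M,\mu)$ with
a spectral gap. Then either:
\begin{itemize}
\item[(Lin)] Each $\Gamma_i$ has a finite index subgroup with a Zariski-dense
representation in a connected non-compact semi-simple Lie group $H_i$. Modulo an
amenable group, the derivative cocycle is virtually semi-conjugated to the
product of these representations. Moreover $d\ge2n$.
\end{itemize}
Or else:
\begin{itemize}
\item[(Ism)] $n=2$, and there are a compact connected semi-simple Lie group $K$,
homomorphisms $\tau_i:\Gamma_i\to K$ with dense image, and a \emph{$C^\infty$
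diffeomorphism} $K\to M$ that conjugates the given action to
$$(g_1,g_2)\,k=\tau_1(g_1)\,k\,\tau_2(g_2)^{-1}.$$
\end{itemize}
\end{mthm}

The meaning of (Lin) is spelled out in Theorem~\ref{T:FM}. Ergodic actions of
Kazhdan groups have a spectral gap, so Theorem~\ref{T:A} covers the setting
of~\cite{FM}. In that setting, we replace $3n$ by the exact bound.

\begin{mthm}\label{T:B}
Suppose that each $\Gamma_i$ has property~(T) and acts ergodically on $(M,\mu)$.
Then
$$\dim M\ge 8\quad\text{if } n=2,\qquad\qquad \dim M\ge 8n\quad\text{if } n\ge3.$$
Equality occurs for every $n\ge2$.
\end{mthm}

\begin{rems}
(1) The gap in Theorem~\ref{T:A} cannot be weakened to ergodicity, as $n$
irrational rotations of the circle show.

(2) To our knowledge, $3n$ was the best bound known for general Kazhdan factors.
Much more is known for higher-rank lattices: see the work of Brown, Fisher and
Hurtado~\cite{BFH} on Zimmer's conjecture, and the classification of
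real-analytic ergodic actions on an open set of full volume by Rodriguez Hertz
and Wang~\cite{RHW}. We do not use these results.

(3) The derivative cocycle alone cannot give Theorem~\ref{T:B}. It is compatible
with a tangent space $\RR^3\oplus\cdots\oplus\RR^3$, with one summand for each
factor. The work lies in showing that no manifold realises this pattern, even
after adding directions along which all the factors are isometric.
\end{rems}

\subsection{Centralisers}
Both proofs use the following result. Note that the elements of the centraliser
are only measurable, and that the measure may be singular.

\begin{mthm}\label{T:C}
Let a countable group $B$ act smoothly on a closed manifold $F$, preserving a
Borel probability measure $\nu$ and with a spectral gap. Then the centraliser of
$B$ in $\Aut(F,\nu)$ is a Lie group of dimension at most $\dim F$.
\end{mthm}

For smooth centralisers of ergodic affine maps, compare~\cite{DWWX}.

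\subsection{Further comments}\label{S:comments}
\noindent\textbf{Optimality.}
Let $\Lambda$ be an irreducible cocompact lattice in $\SL_3(\RR)^n$,
see~\cite{BH}, and let $\Gamma_i=\SL_3(\ZZ)$ act on $\SL_3(\RR)^n/\Lambda$
through the $i$-th factor. Each $\Gamma_i$ is ergodic by Moore's theorem, and
the dimension is $8n$. For $n=2$, take the integer points of the special unitary
group of the standard ternary Hermitian form for $\QQ(\sqrt[4]2)/\QQ(\sqrt2)$.
They form a lattice in $\SL_3(\RR)$ and a dense subgroup of $\SU(3)$. Two copies
of this group act on $\SU(3)$, which has dimension~$8$.

\medskip\noindent\textbf{Without property (T).}
Free subgroups of $\SU(2)$ with spectral gap~\cite{LPS} give examples of (Ism).
The action of $\SL_2(\ZZ)\times\SL_2(\ZZ)$ on
$(\RR^2\otimes\RR^2)/(\ZZ^2\otimes\ZZ^2)$ gives an example of (Lin) with $d=2n=4$.

\medskip\noindent\textbf{Methods.}
Using the gap of one group to control its commutant is Popa's
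principle~\cite{Po}. Applying property~(T) to pairs of nearby points is in the
spirit of~\cite{Z3}. Deducing smoothness from slow growth of derivatives
follows~\cite{FiM,BFH}, and the pruning in Lemma~\ref{L:spread} is a standard
device for expander graphs. The proof of Theorem~\ref{T:B} is a measurable
substitute for Auslander's theorem on lattices and radicals~\cite[Ch.~VIII]{Ra},
and its collapsing argument is inspired by~\cite{Gr}.

\section{General Notations}\label{S:notations}
Manifolds are embedded in a Euclidean space, and $d(x,y)=|x-y|$. The letters
$C,c$ denote positive constants that may change from line to line.

An action of $B$ on a probability space $(X,\mu)$ has a \emph{spectral gap} if
$\|f-\int f\|_2\le C\max_{s\in S}\|sf-f\|_2$ for some finite symmetric
$S\subset B$. Applying this to level sets gives
\begin{equation}\label{e:cheeger}
\|f-\med f\|_1\le C\sum_{s\in S}\|sf-f\|_1 .
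\end{equation}
Thus sets of measure at most $1/2$ grow by a fixed factor under $S$. Hence a
function that changes by a bounded amount under $S$ has exponential tails about
its median.

We write $Z=O^*(r)$ if the random quantity $Z$ satisfies
$\mathrm{Prob}(|Z|>tr)\le Ct^{-c}$ for $t\ge1$, uniformly in the parameters.
This notation is compatible with sums and products. For a smooth action with gap,
the size of an invariant measurable section, frame or metric is $O^*(1)$, and so
is the size of its inverse. Likewise, if $g\neq1$ commutes with $B$ and
$\ell(g)=\|d(x,gx)\|_{L^\delta}$ for a small fixed $\delta>0$, then
\begin{equation}\label{e:conc}
d(x,gx)=O^*(\ell(g)),\qquad d(x,gx)^{-1}=O^*(\ell(g)^{-1}).
\end{equation}

We denote by $X^\omega$ the ultrapower of $X$ with its Loeb measure. An action
with spectral gap is ergodic on $X^\omega$.

\begin{lem}\label{L:bundle}
Let $B$ act on $X$ with spectral gap, and linearly on a measurable Euclidean
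vector bundle $\cW\to X$. The space $\cV$ of invariant sections has dimension at
most the rank of $\cW$. After enlarging $S$, the following hold.
\begin{enumerate}
\item If $S$ acts with bounded norm and $\delta>0$ is small, then
$\inf_{v_0\in\cV}\|v-v_0\|_\delta\le C\max_S\|sv-v\|_\delta$ for all
$v\in L^\delta(\cW)$.
\item If $B$ acts by isometries, the same holds with $\delta=2$.
\end{enumerate}
\end{lem}

\begin{proof}
By ergodicity, linearly independent invariant sections are pointwise independent
almost everywhere. This applies to $\langle S\rangle$ as well, over $X$ and over
$X^\omega$. So we may enlarge $S$ until all $S$-invariant sections lie in $\cV$.

Let $(v_i)$ be a tight sequence with $sv_i-v_i\to0$ in measure for $s\in S$. We
claim that a subsequence converges in measure. If not, we may assume that the
$v_i$ are uniformly separated. The shifted sequences $(v_{i+j})_i$ then form an
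infinite, tight, separated family of $S$-invariant sections over $X^\omega$. This
is impossible in a finite-dimensional space.

If (1) or (2) fails, the claim provides sections $v_i\to0$ in measure with
$\|v_i\|_\delta=1$ and $\|sv_i-v_i\|_\delta\to0$. Apply \eqref{e:cheeger} to
$|v_i|^\delta$. If $\Lambda$ bounds the norms of the elements of $S$, we get
$1\le C(\Lambda^\delta-1)+o(1)$. This is false if $\delta$ is small or
$\Lambda=1$.
\end{proof}

We shall use three standard facts about a Kazhdan group.
\begin{itemize}
\item[(T1)] A cocycle with amenable hull has compact hull~\cite[9.1.1]{Z1}.
\item[(T2)] For a non-singular action, a probability density that is almost
invariant in $L^1$ is close to an invariant one. (Take square roots.)
\item[(T3)] If the group is discrete, its images in $\mathrm{PSL}_2(\CC)$ are
finite~\cite{Z2,GHW}. In particular, a compact Lie group in which it is dense is
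finite or has dimension at least $8$.
\end{itemize}

Finally, here is the superrigidity theorem of Furman and Monod, applied to the
derivative cocycle. We write $\Ramen$ for the amenable radical.

\begin{thm}[{\cite[\S1.2]{FM}}]\label{T:FM}
In the setting of Theorem~\ref{T:A}, there is a finite ergodic extension $Y\to M$
over which the derivative cocycle is cohomologous to a Zariski-dense cocycle into
a connected real algebraic group $L<\GL_d(\RR)$, with the following properties.
The group $L/\Ramen(L)$ is a product $H_1\times\cdots\times H_n$ of possibly
trivial centre-free semi-simple groups without compact factors. The projection of
the cocycle to this product is induced from a product of Zariski-dense
representations $\Gamma_i^*\to H_i$ of finite index subgroups.
\end{thm}

Let $W$ range over the composition factors of the $L$-module $\RR^d$. The image
of $L$ in $\GL(W)$ is reductive. Hence the Lie algebras $\fh_i$ of the $H_i$ act
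on $W$, and $\Ramen(L)$ acts by similarities commuting with them. Let $I(W)$ be
the set of $i$ for which $\fh_i$ acts non-trivially on $W$. If $H_i\ne1$, then
$i\in I(W)$ for some $W$.

\section{From Centralisers to Theorem~\ref{T:A}}
If all $H_i$ are non-trivial, then (Lin) holds, since
$\dim W\ge2^{|I(W)|}\ge2|I(W)|$. So assume $H_1=1$. Put $A=\Gamma_1$ and
$B=\Gamma_2$, and let $\cC$ be the centraliser of $A$ in $\Aut(M,\mu)$. We shall
show that $\cC$ is compact.

\subsection{Expansion with little distortion}
\begin{lem}\label{L:A1}
There are a finite symmetric set $S_1\subset A$, $\kappa>0$ and
$0<\delta_0\le1/2$ such that:
\begin{enumerate}
\item $|\partial E|:=\sum_{s\in S_1}\mu(sE\setminus E)\ge\kappa\mu(E)$ whenever
$\mu(E)\le\delta_0$.
\item For each $\eta>0$ there is a smooth Riemannian metric in which
$\|Ds(x)^{\pm1}\|\le e^\eta$ for all $s\in S_1$, outside a set of measure $\eta$.
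\end{enumerate}
\end{lem}

\begin{proof}
A composition series of $\RR^d$ gives a $\Gamma$-invariant flag of subbundles
over $Y$. The group $A$ preserves a conformal structure on each graded piece. Let
$\beta:\Gamma\times Y\to\RR$ be the logarithm of the Jacobian on one piece,
measured with the Riemannian metric of $M$. Each $\beta(\gamma,\cdot)$ is bounded.

Let $\Pi$ be the projection onto the $B$-invariant functions in $L^2(Y)$, which
form a finite-dimensional space. By Lemma~\ref{L:bundle}(2), there is a finite
average $P$ of elements of $B$ such that $1-P$ is invertible on $\ker\Pi$. Let
$f$ be the corresponding average of the functions $\beta(b,\cdot)$. Since $A$ and
$B$ commute, $(P-1)\beta(a,\cdot)=f\circ a-f$ for $a\in A$. Hence
$$\beta(a,\cdot)=\Pi\beta(a,\cdot)+u-u\circ a,\qquad u=(1-P)^{-1}(1-\Pi)f .$$
Let $A_0$ be the finite index normal subgroup of $A$ fixing every $B$-ergodic
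component of $Y$, and let $A_1=[A_0,A_0]$. The map $a\mapsto\Pi\beta(a,\cdot)$ is
a homomorphism on $A_0$, so $\beta$ is a coboundary on $A_1$.

Thus $A_1$ preserves a measurable metric on every graded piece. Given a finite
set $S_1\subset A_1$, split the flag measurably and rescale the pieces to make
the off-diagonal terms small outside a small set. Sum the resulting metric over
the fibres of $Y\to M$ and approximate it in measure by a smooth metric. This
proves (2) for every finite $S_1\subset A_1$.

If (1) fails for all such $S_1$, there are sets $E_i$ with $\mu(E_i)\to0$ and
$\mu(aE_i\triangle E_i)=o(\mu(E_i))$ for each $a\in A_1$. Let $T\subset A$ lift a
F\o lner set of the amenable group $A/A_1$. The functions $\sum_{t\in T}1_{tE_i}$
have median zero for large $i$, and they contradict \eqref{e:cheeger} for $A$.
\end{proof}

Put $\delta_1=\delta_0/4$.

\begin{lem}\label{L:spread}
For each $\eta>0$ there are a set $\Omega\subset M$ with $\mu(\Omega)\ge1/2$ and
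a constant $C$ with the following property. Let $E\subset\Omega$ satisfy
$\mu(E)\ge e^{-u}$, where $u\ge1$. Then there is a set of measure at least
$\delta_1$ consisting of points $ax$, where $x\in E$ and $a\in A$ is
$Ce^{\eta u}$-bi-Lipschitz on the ball of radius $C^{-1}e^{-\eta u}$ around $x$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{L:A1}(2) with a small $\eta'$. Consider the sets $\Delta$ that
contain the exceptional set and satisfy
$$\mu(\Delta)\le\delta_0/2,\qquad |\partial\Delta|\le|S_1|\eta'+\kappa\mu(\Delta)/2 .$$
By Lemma~\ref{L:A1}(1), they all have measure at most
$2|S_1|\eta'/\kappa\le\delta_1$. This class is non-empty and closed under
increasing unions, so it has a member that is maximal modulo null sets. Let
$\Omega$ be its complement. If $E\subset\Omega$ and $0<\mu(E)\le\delta_1$,
maximality gives
$$\sum_{s\in S_1}\mu\big(sE\cap(\Omega\setminus E)\big)>\kappa\mu(E)/2 .$$
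Hence, if $\mu(E)\ge e^{-u}$, the $S_1$-paths in $\Omega$ that start in $E$ and
have length at most $C_0u$ reach a set of measure at least $\delta_1$. Here $C_0$
does not depend on $\eta'$. In the chosen metric, the elements of $S_1$ are
$e^{2\eta'}$-bi-Lipschitz on balls of a fixed radius around points of $\Omega$.
It remains to take $\eta'\le\eta/(2C_0)$.
\end{proof}

\begin{prop}\label{P:compact}
The group $\cC$ is compact.
\end{prop}

\begin{proof}
Take $\Omega$ for $\eta=1/(4d)$, and partition $M$ into $O(\eps^{-d})$ cells of
diameter at most $\eps$. Let $g_1,\dots,g_N\in\cC$, where $N$ is a large multiple
of $\eps^{-d}$. By Cauchy--Schwarz, there are $i\ne j$ such that $g_ix$ and
$g_jx$ lie in $\Omega$ and in the same cell with probability at least $c\eps^d$.
So $g=g_jg_i^{-1}$ satisfies $d(x,gx)\le\eps$ on a subset of $\Omega$ of measure
at least $c\eps^d$.

Since $g$ commutes with $A$, Lemma~\ref{L:spread} gives $d(x,gx)\le\eps^{1/2}$ on
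a set of measure $\delta_1$. By \eqref{e:conc}, $\ell(g)\le C\eps^{1/2}$. Thus
$\cC$ is totally bounded. It is a Lie group by Theorem~\ref{T:C}, so it is compact.
\end{proof}

The compact Lie group $K=\cC$ contains the image of $B$, so it acts ergodically.
By Mackey's theorem~\cite{Ma}, $M$ is measurably a homogeneous space $K/K_1$. We
now argue as in \cite[\S3.1]{FM}. The group $A$ acts ergodically through
$N_K(K_1)/K_1$, so $K_1$ is normal and hence trivial. We obtain a measure
isomorphism $\fhi:K\to M$ under which $A$ acts by left translations and $\cC$ by
right translations. All $\Gamma_i$ have dense image. If $n\ge3$, then $K$ has two
commuting dense subgroups and is abelian, which contradicts the gap. So $n=2$.

\subsection{Smoothness}
Let $|t|$ be the distance from $t$ to the identity in a bi-invariant metric on
$K$. Theorem~\ref{T:C} gives $\dim K\le d$, and Proposition~\ref{P:lie} below
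gives
\begin{equation}\label{e:lip}
d(\fhi(k),\fhi(kt))=O^*(|t|).
\end{equation}

\begin{lem}
After a change on a null set, $\fhi$ is $\theta$-H\"older for every $\theta<1$.
\end{lem}

\begin{proof}
Fix a large $N$ and a small $\beta>0$. Take $\Omega$ for $\eta=\beta/N$ and view
it in $K$. Let $r=|t|$ be small and put $r'=r^{4\beta}$. We apply
Lemma~\ref{L:spread} with $e^{-u}=r^N$. It gives distortion $Cr^{-\beta}$ on
balls of radius $C^{-1}r^\beta$.

Let $|t'|\le2r'$. The set of $k\in\Omega$ with $d(\fhi(k),\fhi(kt'))>r^{2\beta}$
has measure less than $r^N$. Otherwise this distance would exceed $cr^{3\beta}$
on a set of measure $\delta_1$, contrary to \eqref{e:lip}. Now let $|t'|\le r'$,
and consider the $k\in\Omega$ for which $\fhi(kt')$ and $\fhi(kt't)$ are within
$r^{2\beta}$ of $\fhi(k)$ but more than $r^{1-2\beta}$ apart. For the same
reason, they form a set of measure less than $r^N$. Therefore
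$$Z=\{k: d(\fhi(k),\fhi(kt))>r^{1-2\beta}\}$$
meets $\Omega t'$ in measure at most $3r^N$ for all $|t'|\le r'$. Averaging over
$t'$, we find a ball of radius $r'$ in $K$ that meets $Z$ in measure at most
$6r^N$.

By the gap, the translates of this ball by words of length $C\log(1/r')$ in $A$
cover $K$. There are at most $r^{-C\beta}$ such words, and they are
$r^{-C\beta}$-Lipschitz on $M$. Here $C$ is independent of $N$ and $\beta$. So
$d(\fhi(k),\fhi(kt))\le r^{1-C\beta}$ outside a set of measure $r^{N-C\beta}$.
It follows that $\|d(\fhi(k),\fhi(kt))\|_{L^p}=O(|t|^\theta)$ for all $p<\infty$
and $\theta<1$. Kolmogorov's continuity criterion concludes the proof.
\end{proof}

In particular, $\fhi$ is surjective and everywhere equivariant. Let $a$ be a word
of length $j$ in a fixed finite subset of $A$, so that
$\|a\|_{C^2}\le e^{C_1j}$. Put $r=e^{-2C_1j}$, and let $1/2<\theta<1$. The image
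under $\fhi$ of the $r$-ball around $k$ has volume at least $cr^d$. It lies
within $Cr^\theta$ of $x=\fhi(k)$, and $a$ maps it to within $Cr^\theta$ of $ax$.
By Taylor's formula, in exponential coordinates it is contained in
$$\{v: |v|\le Cr^\theta,\ |Da(x)v|\le Cr^\theta\}.$$
This set has volume at most $Cr^{\theta d}/\|Da(x)\|$. Hence
$\|Da(x)\|\le Cr^{-(1-\theta)d}$ for every $x$. Letting $\theta\to1$, we see that
first derivatives grow subexponentially in $j$. So do all higher derivatives, by
the chain rule after cutting words into long blocks.

Embed $K$ in a matrix algebra $V$ by a unitary representation. Let $A$ act on
$L^2(M,V)$ by $(af)(x)=\tau_1(a)f(a^{-1}x)$. By Lemma~\ref{L:bundle}(2), the
powers of a finite average $P$ converge exponentially to the projection onto the
finite-dimensional space of invariant vectors. If $f$ is smooth, all Sobolev
norms of $P^jf$ grow subexponentially. By interpolation, $P^jf$ converges in
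$C^\infty$. So every invariant vector is smooth, and in particular $\fhi^{-1}$
is smooth.

Thus $\fhi^{-1}$ is a smooth homeomorphism. Its critical set is closed and
$A$-invariant, and is not all of $M$ by Sard's theorem. It is therefore empty,
since $A$ acts minimally on $K$. Finally, $K$ is connected because $M$ is, and
the gap rules out circle quotients. This proves Theorem~\ref{T:A}.\qed

\section{The Centraliser Theorem}
We prove Theorem~\ref{T:C} in a more precise form. Let $\cC$ be the centraliser,
with the topology of convergence in measure. Let $\cV$ be the space of
$B$-invariant measurable vector fields, so that $\dim\cV\le\dim F$.

\begin{prop}\label{P:lie}
The group $\cC$ is a Lie group. Let $\fc$ be its Lie algebra.
\begin{enumerate}
\item If $\Phi$ is an invariant measurable section of a smooth vector bundle with
a smooth linear $B$-action, then $\Phi(e^\xi x)-\Phi(x)=O^*(|\xi|^{0.9})$ for
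small $\xi\in\fc$.
\item There is an injective linear map $\fc\to\cV$, $\xi\mapsto V_\xi$, such that
$e^\xi x-x=V_\xi(x)+O^*(|\xi|^{3/2})$ for small $\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
The function $\ell(gh^{-1})^\delta$ is a right-invariant metric defining the
topology of $\cC$, and $\ell(g^{-1})=\ell(g)$. The tangential part of $gx-x$ is a
vector field which is $S$-invariant up to $O(d(x,gx)^2)$. By \eqref{e:conc} and
Lemma~\ref{L:bundle}(1), there is $v_g\in\cV$ with
\begin{equation}\label{e:vg}
gx-x=v_g(x)+O^*(\ell(g)^2).
\end{equation}
Hence $\ell(gh^{-1})\le C(\|v_g-v_h\|+r^2)$ whenever $\ell(g),\ell(h)\le r$. As
$\cV$ has finite dimension, for small $r$ the ball $\{\ell\le r\}$ is covered by
finitely many translates of $\{\ell\le r/2\}$. By iteration, small balls are
totally bounded. They are symmetric, so every sequence in such a ball has a
subsequence that converges together with its inverses. Thus $\cC$ is locally
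compact.

As $g\to1$, we have $v\circ g\to v$ in $L^\delta$, uniformly on the unit sphere
of $\cV$. So \eqref{e:vg} gives $\ell(g^2)=(2+o(1))\,\ell(g)$. Therefore $\cC$
has no small subgroups, and it is a Lie group by the Gleason--Yamabe
theorem~\cite{MZ}. Repeated squaring also gives
\begin{equation}\label{e:ell}
\ell(e^\xi)=|\xi|^{1+o(1)}\qquad(\xi\to0).
\end{equation}

For (1), use $\Phi$ to embed $(F,\nu)$ in the projective completion of the
bundle. This changes neither the measure-preserving action nor $\cC$. Apply
\eqref{e:conc} and \eqref{e:ell} there, and recall that $\Phi=O^*(1)$.

For (2), apply (1) to a basis of $\cV$. Together with \eqref{e:vg}, it gives
$v_{gh}=v_g+v_h+O(r^{3/2})$ for $g,h$ within Riemannian distance $r$ of the
identity. So $2^jv_{\exp(2^{-j}\xi)}$ converges to a field $V_\xi$ satisfying the
stated estimate. The map $\xi\mapsto V_\xi$ is additive and locally bounded,
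hence linear. It is injective by \eqref{e:ell}.
\end{proof}

\section{Flows along Stable Manifolds}
The examples for Theorem~\ref{T:B} were given in Section~\ref{S:comments}. In
this section and the next, we assume that the $\Gamma_i$ are Kazhdan and that the
bound fails, and we derive a contradiction. By (T3), we are in case (Lin).

\begin{lem}\label{L:count}
There are two factors $A$ and $B$ of $\Gamma$ with the following properties. Let
$\cE\subset TM$ be the sum of the stable Oseledets bundles $E^s(a)$, $a\in A$.
\begin{enumerate}
\item $\cE\ne0$, and $A$ preserves a measurable metric on $TM/\cE$.
\item The hull of $B$ on $\cE$ is compact and virtually abelian.
\item If $\fh$ is a non-compact simple subalgebra of the Lie algebra of the hull
of $A$, then all composition factors of $\fh$ on $\CC^d$ have dimension at
most $7$.
\end{enumerate}
\end{lem}

\begin{proof}
By (T3), no $\fh_i$ has a factor $\mathfrak{sl}_2(\RR)$ or $\mathfrak{sl}_2(\CC)$.
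So the irreducible summands of $W\otimes\CC$ under $\bigoplus\fh_i$ have
dimension at least $3^{|I(W)|}$. If $n\ge3$, then $d<8n$, so after renumbering
$$\sum_{W:\ 1\in I(W)}\frac{\dim W}{|I(W)|}<8 .$$
Hence every $W$ with $1\in I(W)$ is of one of two kinds:
\begin{itemize}
\item $I(W)=\{1\}$ and $\dim W\le7$;
\item $|I(W)|=2$ and $\dim W\le15$, which happens for at most one $W$.
\end{itemize}
If $n=2$, then $d\le7$ and only the first kind occurs. In both cases some index
$k\ne1$ lies in none of these sets $I(W)$. Put $A=\Gamma_1$ and $B=\Gamma_k$.
Then (3) holds, because $\fh$ acts on each $W$ through $\fh_1$.

If $1\in I(W)$, then $W\otimes\CC$ is irreducible under $\bigoplus\fh_i$ or is a
sum of two modules of dimension $3$. The commutant is therefore $\RR$, $\CC$ or
$M_2(\RR)$. So $B$ acts on $W$ through a virtually abelian group of similarities.
If $1\notin I(W)$, the exponents of $A$ on $W$ vanish by (T1). It follows that
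the hull of $B$ on each $E^s(a)$, and hence on $\cE$, is virtually soluble. Now
(T1) gives (2).

The bundle $\cE$ is $\Gamma$-invariant, so it corresponds to an $L$-submodule.
All exponents of all $a\in A$ vanish on the quotient. A Zariski-dense subgroup of
$H_1$ contains an $\RR$-regular element~\cite{BL}, so no composition factor $W$
of the quotient has $1\in I(W)$. This and (T1) give (1).
\end{proof}

\begin{prop}\label{P:flows}
There is a principal bundle $X\to M$, $p\mapsto\bar p$, with compact virtually
abelian structure group $J$, on which $B$ acts ergodically. The following groups
act on $X$, preserve its measure and commute with $B$:
\begin{itemize}
\item an extension $\tA$ of $A$ by $J$, covering the action of $A$;
\item a connected nilpotent Lie group $N$, normalised by $\tA$.
\end{itemize}
The Lie algebra of $N$ is generated by an $\tA$-invariant subspace $\fe$, spanned
by vectors that are contracted by elements of $\tA$. Each $p\in X$ is an
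isomorphism $p:\fe\to\cE_{\bar p}$, and
$$bp=Db\circ p,\qquad (ap)\circ\Ad(a)=Da\circ p\qquad(b\in B,\ a\in\tA).$$
Finally, $T_w=\exp w$ satisfies
\begin{equation}\label{e:flow}
\overline{T_wp}-\bar p=p(w)+O^*(|w|^{3/2})\qquad(w\in\fe\text{ small}).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: frames.} In a vector bundle over an ergodic $B$-space, call
\emph{bounded part} the largest invariant subbundle with an invariant metric. It
carries every invariant probability measure lifting the base measure, because a
probability measure that spans a vector space has compact stabiliser.

Let $\cB\supset\cE$ be the bounded part of $TM$, and let $k$ be its rank. Let
$\hX$ be a $B$-ergodic component of its orthonormal frame bundle. This is a
principal bundle with compact group $\hJ$. Any two ergodic lifts of $\mu$ to the
bundle of all frames of $\cB$ differ by an element of $\GL_k(\RR)$. So every
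$a\in A$ lifts to $\hX$ as $p\mapsto Da\circ p\circ g$, for some $g$ normalising
$\hJ$. These lifts form an extension $\tA$ of $A$ by $\hJ$. It is a Kazhdan
group, and its action on $\fj=\mathrm{Lie}(\hJ)$ is bounded.

View $\hX$ in the projective completion $F$ of $TM^k$. Let $\cC$, $\fc$ and $\cV$
be as in Proposition~\ref{P:lie}. Over $\hX$, the bundle $TF$ is an extension of
$TM$ by $TM^k$, and the bounded part of $TM$ has trivial cocycle. The bounded
part of $TF$ is thus an orthogonal extension of two trivial cocycles. Hence it is
spanned by $\cV$.

\smallskip
\emph{Step 2: ergodic $B$-self-joinings of $\hX$ near the diagonal are graphs of
elements of $\cC$.} For such a joining $\zeta$, put
$\ell(\zeta)=\|d(p,q)\|_{L^\delta(\zeta)}$. By property~(T), \eqref{e:conc} holds
uniformly in $\zeta$. As $\ell(\zeta)\to0$, every limit of the laws of
$(p,(q-p)/\ell(\zeta))$ is an invariant probability measure on $TF$. By Step~1,
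it is carried by the span of $\cV$. So the coordinates of $(q-p)/\ell(\zeta)$ in
a basis of $\cV$ are almost invariant, and hence almost constant by the uniform
gap. That is,
$$q-p=v_\zeta(p)+o(\ell(\zeta))\quad\text{in }L^\delta(\zeta),
\qquad\text{with }v_\zeta\in\cV .$$

Fix $\zeta$ with $\ell(\zeta)$ small. Consider the ergodic joinings $(p,q,q')$ in
which $(p,q)$ and $(p,q')$ both have law $\zeta$. Let $r\le C\ell(\zeta)$ be the
supremum of the values of $\ell$ on the laws of $(q,q')$. Suppose that $r>0$, and
choose a joining with value at least $0.9r$. Glue two copies of it to get
$(p,q,q',q'')$, and pass to an ergodic component. The displacement $q''-q$ is
twice $q'-q$, up to an error much smaller than $r$. This contradicts the
definition of $r$. So $r=0$, which means that $q$ is a function of $p$. By
symmetry, $\zeta$ is the graph of an automorphism.

\smallskip
\emph{Step 3: stable directions are attained.} Projecting $V_\xi(p)$ to $TM$
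gives an $\tA$-equivariant linear map $p_*:\fc\to T_{\bar p}M$. Its kernel is
$\fj$. Indeed, if $p_*\xi=0$, then $e^{t\xi}$ moves base points by
$O^*(t^{3/2})$, and hence does not move them at all. It then lies in $\hJ$ by
ergodicity. We claim that $p_*\fc\supset E^s(a)$ for $a\in A$.

The group $B$ acts non-singularly on the space of pairs $(p,q)$ such that
$\bar q$ lies on the Pesin stable manifold of $\bar p$ for $a$. Choose a
measurable trivialisation $\hX=M\times\hJ$. Define a probability measure on these
pairs as follows. The point $p$ is random. The point $\bar q$ is uniform in the
$\eps$-ball of the stable leaf, for the $B$-invariant metric at $\bar p$. The
$\hJ$-coordinate of $q$ is uniform in the $\sigma$-ball around that of $p$.

The stable foliation is absolutely continuous~\cite{BP}. By Lebesgue's density
theorem along the leaves, our measure is almost $B$-invariant for fixed $\sigma$
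as $\eps\to0$. By (T2), it is close in total variation to an invariant measure.
The marginals of the latter are absolutely continuous, so it is a joining. Let
$\sigma\to0$ slowly. By Step~2, most of its ergodic components are graphs of
elements $je^\xi$, with $j\in\hJ$ and with $\xi$ small in a fixed complement of
$\fj$. By Proposition~\ref{P:lie}(2), the direction of $\bar q-\bar p$ is then
close to $p_*\fc$ with high probability. This direction is spread over all of
$E^s(a)$, which proves the claim.

Let $\fc^s(a)$ be the subspace contracted by $\Ad(a)$, for $a\in\tA$. Comparing
exponents, we see that $p_*$ maps $\fc^s(a)$ isomorphically onto $E^s(a)$. Let
$\fe$ be the sum of these subspaces, and $\fn$ the Lie algebra that it generates.

\smallskip
\emph{Step 4: $\fn$ is nilpotent.} Suppose that $\fs=\fn/\mathrm{rad}(\fn)$ is
non-zero. Then $\tA$ is unbounded in $\Aut(\fs)$. By property~(T) and (T3), the
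Zariski closure of $\Ad(\tA)$ has a non-compact simple Levi factor $\fh$ that
acts non-trivially on $\fs$ and is neither $\mathfrak{sl}_2(\RR)$ nor
$\mathfrak{sl}_2(\CC)$. Derivations of $\fs$ are inner, so the adjoint
representation of $\fh$ occurs in $\fs$, and hence in $\fc/\fj$. Its complex
composition factors have dimension at least $8$.

By Borel density, the hull of the constant cocycle $\Ad$ on $\fc/\fj$ contains
$\fh$. But $\fc/\fj$ is an invariant subbundle of $TM$ over $\hX$. So $\fh$ lifts
to the hull of $A$, contradicting Lemma~\ref{L:count}(3). Thus $\fn$ is soluble.
It is generated by contracted vectors, which are ad-nilpotent, so it is nilpotent.

\smallskip
\emph{Step 5: the quotient.} Let $J_1$ be the kernel of the action of $\hJ$ on
the frames of $\cE$. Then $J=\hJ/J_1$ is the hull of $B$ on $\cE$. The group
$\hJ$ preserves each $\fc^s(a)$, and $p_*$ is injective there. So $J_1$ is
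exactly the centraliser of $\fe$ in $\hJ$. An element of $\fe\cap\fj$ acts on
$\fn$ both nilpotently and semi-simply, so it lies in $\mathrm{Lie}(J_1)$. Put
$X=\hX/J_1$, and replace $\tA$, $\fe$ and $N=\exp\fn$ by their images for the
action on $X$. All the assertions follow.
\end{proof}

Fix a $J$-invariant Euclidean structure on $\fe$ and an $A$-invariant metric on
$TM/\cE$. By the \emph{data} at $p$ we mean the frame $p$ and this metric. The
data and their inverses are $O^*(1)$. Moreover,
\begin{equation}\label{e:data}
\text{the data at $T_wp$ and at $p$ differ by } O^*(|w|^{0.9}).
\end{equation}
For the frame, this is Proposition~\ref{P:lie}(1). For the metric, note that $B$
acts linearly on the finite-dimensional space of $A$-invariant quadratic forms on
$TM$. A basis of this space is a $B$-invariant section once the action is twisted
by that representation, so the same proposition applies.

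The next lemma is Brin's argument for H\"older continuity, see~\cite{BP}.

\begin{lem}\label{L:holder}
There is $c_0>0$ with the following property for small $t$. Outside a subset of
$M$ of measure $t^{c_0}$, the angle between $\cE_x$ and $\cE_y$ is at most
$t^{c_0}$ whenever $d(x,y)\le t$.
\end{lem}

\begin{proof}
Finitely many of the $\fc^s(a)$ span $\fe$, and the data are $O^*(1)$. So it
suffices to treat one bundle $E^s(a)$. In terms of the data, $Da$ is block
triangular, with one diagonal block equal to $\Ad(a)$ and the other orthogonal.
Hence there is $\chi>0$ such that, outside a set of measure $Ce^{-cj}$, the map
$Da^j$ has norm at most $e^{-2\chi j}$ on $E^s(a)$ and conorm at least
$e^{-\chi j}$ on $TM/E^s(a)$. Also $\|Da^j(x)-Da^j(y)\|\le e^{Cj}t$. So a unit
vector of $E^s(a)_x$ lies within $e^{\chi j}(e^{-2\chi j}+e^{Cj}t)$ of
$E^s(a)_y$. Take $j$ to be a small multiple of $\log(1/t)$.
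\end{proof}

\section{Collapsing the Nilpotent Orbits}
We now average over larger and larger pieces of $N$-orbits, thickened by $\eps$.
At a critical size, they just fill $X$. In the limit $\eps\to0$, this produces
eigenfunctions for $B$ which cannot exist.

\subsection{Gaussian kernels}
A \emph{kernel} is an integrable function on $X\times X$, and $\|\cdot\|$ is its
$L^1$-norm. Kernels are composed as operators. Composing on either side with an
average of measure-preserving maps does not increase the norm. We write
$D\approx D'$ if $\|D-D'\|\to0$ as $\eps\to0$.

Put $r=\eps^{1-c_1}$, where $c_1>0$ is small compared with $c_0$. Let
$\sigma=\sigma(\eps)\to0$ and $R=R(\eps)\to\infty$ slowly enough for the
arguments below, with $R\sigma\to0$. Let $m=\dim\fe$.

Let $t>0$, let $\Sigma$ be a positive definite matrix on $\fe$, and let $p\in X$
lie over $x$. Choose $w\in\fe$ Gaussian with covariance $r^2\Sigma$. Choose
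$u\in\cE_x^\perp\cong T_xM/\cE_x$ Gaussian with standard deviation $t\eps$ for
the invariant metric. Let $k(p,y)$ be the density of $y=\exp_x(p(w)+u)$,
discarding vectors beyond the injectivity radius. For $q\in X$ over $y$, put
$$\vartheta(p,q)=\tr(p^{-1}\Pi_x\,q),\qquad
D^t_\Sigma(p,q)=\frac{k(p,y)}{z}\,
\exp\Big(-\frac{|m-\vartheta(p,q)|}{(t\sigma)^2}\Big).$$
Here $\Pi_x$ is the ambient orthogonal projection onto $\cE_x$, and
$z=\int_J\exp(-(m-\tr j)/(t\sigma)^2)\,dj$. We abbreviate $D^t=D^t_{t^2I}$ and
$D=D^1$. Let $\psi_\Sigma$ be the average of $T_w$, for $w$ as above.

\begin{lem}\label{L:kernel}
The following hold for fixed $t$, uniformly for $\Sigma$, $\Sigma'$ and $a\in\tA$
in compact sets.
\begin{enumerate}
\item Start at a random $p$ and take a fixed number of steps with these kernels.
In coordinates at $p$, rescaled by $(r,\eps,\sigma)$, the path is asymptotically
a walk with independent Gaussian increments, in total variation. In particular,
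the kernels are asymptotically symmetric and bistochastic. Any fixed measurable
function on $X$ is nearly constant along the path with high probability.
\item $\|aD^t_\Sigma a^{-1}-D^t_{\Ad(a)\Sigma\Ad(a)^T}\|=O(\eps^c)$.
\item $\|\psi_{\Sigma'}D^t_\Sigma-D^t_{\Sigma+\Sigma'}\|=O(\eps^c)$.
\item $T_wD^t_\Sigma\approx D^t_\Sigma T_w$, uniformly for $|w|=O(Rr)$.
\end{enumerate}
\end{lem}

\begin{proof}
Outside an event of probability $\eps^c$, the data at $p$ and the normalised
Gaussian variables are at most $\eps^{-c'}$, with $c'$ as small as we wish. On
the complement of that event, the law of $y$ has density at most
$\eps^{-C(c_1+c')}$. So Lemma~\ref{L:holder} shows that, with probability
$1-O(\eps^c)$,
\begin{equation}\label{e:angle}
\angle(\cE_x,\cE_y)\le\eps^{c_0/2}=o\big(\eps/(Rr)\big).
\end{equation}
Powers of $1/\sigma$ are absorbed in the error terms $\eps^c$.

(1) Fix a bound for the data at $p$ and for the Gaussian variables. By
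\eqref{e:angle}, the points $x$ that can lead to a given $y$ lie in a box around
$y$ of size $O(r)$ along $\cE_y$ and $O(\eps)$ across it. So the law of $y$ is
uniformly integrable. By Lusin's theorem, with probability tending to $1$, the
metric at $y$ is close to that at $x$, and $q=p\circ j+o(1)$ for some $j\in J$.
Then $m-\vartheta=\|j-1\|^2/2+o(1)$. As $\sigma\to0$ slowly, $j$ is
asymptotically Gaussian at scale $\sigma$. Together with \eqref{e:angle}, this
gives (1).

(2) Replacing $a$ by $Da(x)$ in exponential coordinates costs $O(\eps^c)$, since
$r^2\ll\eps$. The map $Da(x)$ preserves the law of $u$. It sends $w$ to
$\Ad(a)w$ plus a shift of size $O^*(\eps)$ that depends on $u$. This shift costs
$O(\eps^c)$, since $\eps\ll r$. By \eqref{e:angle}, $q=p\circ g+O(\eps^c)$, where
$g=p^{-1}\Pi_xq$. Therefore
$aq=(ap)\circ\Ad(a)\,g\,\Ad(a)^{-1}+O(\eps^c)$. The trace $\vartheta$ changes
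only by $O(\eps^c)$.

(3) By \eqref{e:flow} and \eqref{e:data}, replacing $p$ by $T_wp$ shifts the
Gaussian by $p(w)$, up to errors $O^*(r^{3/2})\ll\eps$. It changes $\vartheta$ by
$O(\eps^c)$. Now average over $w$.

(4) By \eqref{e:flow}, applying $T_w$ to both points changes $y-x$ by
$q(w)-p(w)+O^*((Rr)^{3/2})$. Along $\cE_x$ this is $o(r)$, by (1) and because
$R\sigma\to0$. Across $\cE_x$ it is $o(\eps)$, by \eqref{e:angle}. The data
change negligibly by \eqref{e:data}. So
$D^t_\Sigma(T_wp,T_wq)/D^t_\Sigma(p,q)\to1$ in probability. The two kernels have
the same mass, and (4) follows.
\end{proof}

\subsection{The Kronecker factor}
Two commuting ergodic groups have the same Kronecker factor. Indeed, the isotypic
component of a finite-dimensional representation of one group has finite
dimension and is preserved by the other. Let $Z$ be the common Kronecker factor
of $\tA$ and $B$ on $X$. The group $N$ acts trivially on $Z$ by Mautner's
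argument, since $\tA$ contracts its generators.

\begin{lem}\label{L:kron}
The factor $Z$ is finite.
\end{lem}

\begin{proof}
It suffices to show that the Kronecker factor of $M$ is finite. Indeed, $Z$ is
then a finite union of orbits of the torus $J^0$. Finite index subgroups of $B$
act ergodically on these orbits by translations, so they are points by
property~(T).

As after Proposition~\ref{P:compact}, the Kronecker factor of $M$ is a compact
group $G$. The group $A$ acts on the left, the other factors act on the right,
and all have dense image. If $n\ge3$, then $G$ is abelian and hence finite.

Let $n=2$, so that $d\le7$. Let $G'$ be a Lie quotient of $G$ and $f:X\to G'$ the
factor map. Let $\nu_p$ be the law of $f(p)^{-1}f(q)$, where $q$ has law
$D(p,\cdot)$. Parts (3) and (4) of Lemma~\ref{L:kernel} give
$D^1_\Sigma\psi_{\Sigma'}\approx D^1_{\Sigma'}\psi_\Sigma$. As $f$ is
$N$-invariant, the law $\nu_p$ is asymptotically insensitive to the choice of
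$\Sigma$. By part (2), it is almost $\tA$-invariant as a function of $p$. By
property~(T), applied to $\sqrt{\nu_p}$, it is close to its average $\nu^\eps$
for most $p$. The errors are uniform in $G'$. Using $D^t$ instead of $D$ gives
$\nu^{t\eps}$, up to $o(1)$.

Fix a small $\delta>0$ with $1/\delta\in\ZZ$. Let $(p,q)$ have law $D^\delta$,
and put $g=f(p)^{-1}f(q)$. Comparing $D(p,\cdot)$ with $D(q,\cdot)$ by
Lemma~\ref{L:kernel}(1), we get
\begin{equation}\label{e:shift}
\|g\nu^\eps-\nu^\eps\|\le C\delta|\xi|+o(1)\quad\text{in probability},
\end{equation}
where $\xi$ is a standard Gaussian vector. Note also that
$k(p,\cdot)\le C\eps^{-d}$ for $p$ in a set of measure $0.9$.

Suppose that $\nu^\eps$ gives mass at least $0.9$ to a small ball of radius $s$
about the identity. By \eqref{e:shift}, with probability $0.95$ the powers $g^j$
with $j\le c/\delta$ all have norm at most $2s$. Then $|g|\le C\delta s$. So
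$\nu^{\delta\eps}$ gives mass at least $0.9$ to the ball of radius $C\delta s$.
Given $\theta<1$, choose $\delta$ small and iterate. We find arbitrarily small
$\eps$ for which $\nu^\eps$ gives mass $0.9$ to a ball of radius $C\eps^\theta$.
This ball has Haar measure at least $c\eps^d$, by the bound on $k$. Thus
$\dim G'\le d\le7$, and $G'$ is finite by (T3).

Now suppose that $\nu^\eps(\{1\})\ge0.9$ and $\eps<\eps_0$, where $\eps_0$ is
small and independent of $G'$. By \eqref{e:shift},
$\nu^{\delta\eps}(\{1\})\ge1-\delta^3$. Taking $4/\delta^2$ such steps, we get
$\nu^{2\eps}(\{1\})\ge0.9$. Since $\nu^\eps(\{1\})\to1$ as $\eps\to0$, we reach
some $\eps\in[\eps_0/2,\eps_0]$ with $\nu^\eps(\{1\})\ge0.9$. The bound on $k$
gives $|G'|\le C\eps_0^{-d}$. So the Lie quotients of $G$ have bounded order, and
$G$ is finite.
\end{proof}

Let $\EE$ be the kernel of the conditional expectation onto $Z$. The
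$\tA$-invariant or $B$-invariant kernels are exactly the functions on
$Z\times Z$.

\subsection{Long averages}
For $a\in\tA$, let $|a|$ be the word length of its image in $A$. Define
$$Q_l=\text{convex hull of }\{\Ad(a)w:\ |a|\le l,\ w\in\fe,\ |w|\le1\}.$$
Then $Q_l\subset Q_{l+1}\subset CQ_l$, and $\Ad(a)Q_l\subset Q_{l+|a|}$. Since
$\fe$ is spanned by contracted vectors, $Q_{l_0}\supset2Q_0$ for some $l_0$.
Consequently
\begin{equation}\label{e:Q}
Q_{l+j}\supset ce^{cj}Q_l .
\end{equation}
Among the vectors $\Ad(a)w$ defining $Q_l$, choose a basis $e_1,\dots,e_m$ of
maximal determinant. Its unit cube is comparable with $Q_l$, uniformly in $l$.

Let $U$ be the free nilpotent Lie group on $m$ generators, of the same class as
$N$. Let $|h|$ be the distance from $h$ to the identity in a left-invariant
Riemannian metric. Let $\pi_l:U\to N$ send the generators of the Lie algebra to
the vectors $Rr\,e_i$. Passing from $l$ to $l+1$, or conjugating by an element of
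a compact subset of $\tA$, changes $\pi_l$ by an automorphism in a compact subset
of $\Aut(U)$.

For $\fhi\in L^1(U)$, put $\fhi_l=\int\pi_l(h)\fhi(h)\,dh$. Let $\fhi^t$ be the
probability density proportional to $e^{-|h|/t}$.

\begin{lem}\label{L:commute}
Fix $t>0$ and $\fhi\in L^1(U)$. The following hold uniformly for
$l\le\log^4(1/\eps)$.
\begin{enumerate}
\item $\fhi_l\,aD^ta^{-1}\approx\fhi_lD^t$, uniformly for $|a|\le l+1$.
\item $\fhi_l\,\pi_l(h)D^t\approx\fhi_lD^t\pi_l(h)$, uniformly for $h$ in compact
sets.
\item $\fhi^s_lD^t\approx D^t\fhi^s_l$ for fixed $s>0$.
\end{enumerate}
\end{lem}

\begin{proof}
By density, we may assume that $\fhi$ is smooth and compactly supported.

(1) Write $a=s_1s_2\cdots$ with lifts of generators, and put $a_j=s_1\cdots s_j$
and $\fhi'=a_j^{-1}\fhi_la_j$. By \eqref{e:Q}, the norm of $\Ad(a_j)w$ with
respect to $Q_l$ is at most $Ce^{-c(l-j)}|w|$. Hence $\fhi'\psi_\Sigma-\fhi'$ has
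total variation at most $Ce^{-c(l-j)}/R$, for bounded $\Sigma$. By parts (2) and
(3) of Lemma~\ref{L:kernel}, for a suitable $\Sigma$, consecutive terms in
$$\fhi's_{j+1}D^ts_{j+1}^{-1},\quad \fhi'D^t_\Sigma,\quad
\fhi'\psi_{t^2I}D^t_\Sigma,\quad \fhi'\psi_\Sigma D^t,\quad \fhi'D^t$$
differ by $O(e^{-c(l-j)}/R+\eps^c)$. Conjugate back by $a_j$ and sum over $j$.
The total error is $O(1/R+(l+1)\eps^c)$, which tends to $0$.

(2) Suppose first that $h$ lies on the one-parameter group of a generator. Then
$\pi_l(h)=aT_wa^{-1}$ with $|a|\le l$ and $|w|=O(Rr)$. By
Lemma~\ref{L:kernel}(4), $\pi_l(h)$ asymptotically commutes with $aD^ta^{-1}$.
Apply (1) to $\fhi$ and to its translate by $h$. The elements of a compact subset
of $U$ are products of boundedly many bounded elements of this kind, so the
general case follows.

(3) By (2), $\fhi^\delta_lD^t\fhi^s_l\approx\fhi^\delta_l\fhi^s_lD^t$. As
$\delta\to0$, the right side tends to $\fhi^s_lD^t$. Likewise,
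$\fhi^s_lD^t\fhi^\delta_l\approx\fhi^s_l\fhi^\delta_lD^t$ has the same limit. The
two left sides are asymptotically transposes of each other. So $\fhi^s_lD^t$ is
asymptotically symmetric, which is (3).
\end{proof}

Put $P^t_l=\fhi^t_lD^t$ and $P_l=P_l^1$. These kernels are asymptotically
symmetric and bistochastic. They are asymptotically carried by pairs of points in
the same atom of $Z$. Moreover,
\begin{equation}\label{e:approxid}
\lim_{s\to0}\ \limsup_{\eps\to0}\ \|P^s_lP^t_l-P^t_l\|=0 .
\end{equation}
For families of non-negative kernels, write $P\preccurlyeq P'$ if
$\lim_{C\to\infty}\limsup_{\eps\to0}\|(P-CP')_+\|=0$. Write $P\asymp P'$ if this
holds in both directions. Any two non-degenerate Gaussians are related in this
way. So are the densities $\fhi^t$, their translates and their images under
automorphisms. Hence
\begin{equation}\label{e:contig}
P^t_l\asymp P_l\asymp P_{l+1},\qquad gP^t_lg^{-1}\asymp P^t_l .
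\end{equation}
The last relation holds uniformly for $t\le1$, and for $g$ in a compact subset of
$B$, of $\tA$ or of $U$ (acting through $\pi_l$). For $\tA$ and $U$, use
Lemma~\ref{L:commute}. An element of $B$ commutes with $N$, preserves the frames,
and only changes the transverse covariance, by an $O^*(1)$ matrix.

\subsection{The critical level}
\begin{lem}\label{L:critical}
For small $\eps$, there is $l<\log^4(1/\eps)-1$ with
$\|P_l-\EE\|\ge1>\|P_{l+1}-\EE\|$.
\end{lem}

\begin{proof}
The kernel $P_0$ concentrates near the diagonal, so $\|P_0-\EE\|\to2$. It
suffices to find $l=O(\log^3(1/\eps))$ with $P_l\approx\EE$.

Truncate $D$ at $\eps^{-C}$, which changes it by $o(1)$. The entropy
$H(P_l)=\int P_l\log P_l$ then lies between $-1$ and $C\log(1/\eps)$. Let $u$ be
an integer close to a large multiple of $\log(1/\eps)$. By \eqref{e:Q},
$\fhi^1_{l+u}P_l$ and $P_{l+u}$ differ uniformly by at most $\eps$. Moreover,
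$$H(P_l)-H(\fhi^1_{l+u}P_l)$$
is the $\fhi^1$-average over $h$ of the relative entropy of $\pi_{l+u}(h)P_l$
with respect to $\fhi^1_{l+u}P_l$. Summing over $l=u,2u,\dots,u^3$, we find an
$l$ for which this quantity is $o(1)$. By Pinsker's inequality,
$\pi_{l+u}(h)P_l\approx P_{l+u}$ for $\fhi^1$-most $h$.

Let $a\in\tA$ with $|a|\le1$, and write $a\fhi^1_{l+u}a^{-1}=\fhi'_{l+u}$. The
density $\fhi'$ is equivalent to $\fhi^1$ and ranges in a compact subset of
$L^1(U)$. By Lemma~\ref{L:commute}(1) and \eqref{e:Q},
$$aP_{l+u}a^{-1}\approx\fhi'_{l+u}D\approx\fhi'_{l+u}P_l\approx P_{l+u}.$$
By (T2), $P_{l+u}$ is close to an $\tA$-invariant kernel, that is, to a function
on $Z\times Z$. It is asymptotically bistochastic and carried by the diagonal of
$Z\times Z$. So $P_{l+u}\approx\EE$.
\end{proof}

Fix this $l=l(\eps)$ and drop it from the notation. From now on, limits are taken
along an ultrafilter $\omega$ on a sequence $\eps\to0$.

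\begin{lem}\label{L:UI}
We have $P^t\preccurlyeq1$ for all $t$. Consequently, $P^t$ maps the unit ball of
$L^\infty(X^\omega)$ to a precompact subset of $L^2(X^\omega)$.
\end{lem}

\begin{proof}
By \eqref{e:contig}, it suffices to treat $P$. We first show that, as measures on
triples,
\begin{equation}\label{e:harnack}
P(p,q)\,P(p,q')\preccurlyeq P(p,q)\,P(q,q').
\end{equation}
The point $q$ is obtained from $p$ by a step $p'=\pi(h)^{-1}p$ followed by a
$D$-step. The form of $\fhi^1$ gives $P(p,\cdot)\le e^{|h|}P(p',\cdot)$. By
Lemma~\ref{L:commute}(3), we may replace $P$ by $D\fhi^1$. By
Lemma~\ref{L:kernel}(1), the laws $D(p',\cdot)$ and $D(q,\cdot)$ are
asymptotically two translates of a Gaussian, at a tight distance from each other.
This proves \eqref{e:harnack}.

Put $\beta(p)=\int\min(P(p,q),1)\,dq$. Replace the first factor on both sides of
\eqref{e:harnack} by $\min(P(p,q),1)$, and integrate over $q$. This gives
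$\beta(p)P(p,q')\preccurlyeq1$. The set $\{\beta>0\}\subset X^\omega$ has
positive measure, because $\|P_{l+1}-\EE\|<1$ and $P_{l+1}\asymp P$. It is
$B$-invariant by \eqref{e:contig}, hence conull. So $P\preccurlyeq1$.

Finally, uniformly bounded kernels have bounded Hilbert--Schmidt norm, so they
induce compact operators on $L^2(X^\omega)$. Approximating $P^t$ by such kernels
gives the second assertion.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{T:B}]
The groups $B$ and $U$ act on $X^\omega$ and commute. We let $\tA$ act through
all sequences $(a_\eps)$ of bounded length. A finite-dimensional subspace of
$L^2(X^\omega)$ that is invariant under $B$, or under these sequences, gives an
almost invariant family of kernels. By property~(T), it is contained in $L^2(Z)$.

Let $\cA$ be the set of $f\in L^\infty(X^\omega)$ such that $P^tf\to f$ in $L^2$
as $t\to0$. Equivalently, $\iint|f(p)-f(q)|^2P^t(p,q)\to0$. So $\cA$ is a
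self-adjoint algebra, and by \eqref{e:contig} it is invariant under $B$, $\tA$
and $U$. By \eqref{e:approxid}, it contains $P^tf$ for every bounded $f$.

It follows that $U$ acts continuously on $\cA$ for the $L^2$-norm, and that
$\fhi^s$ tends to the identity on $\cA$ as $s\to0$. The group $\tA$ normalises
this action. By Lemma~\ref{L:commute}, the operator $D^t$ preserves $\cA$ and
commutes there with $U$ and with $\tA$.

Let $U=U_1\supset U_2\supset\cdots$ be the lower central series, and let $\cA_j$
be the algebra of $U_j$-invariant elements of $\cA$. We show by induction that
$\cA_j=L^\infty(Z)$.

On $\cA_1$ we have $P^t=D^t$, and this operator commutes with $\tA$. By
Lemma~\ref{L:UI}, the $\tA$-orbit of $P^tf$ is precompact for $f\in\cA_1$. Hence
so is the orbit of $f$. Thus $\cA_1=L^\infty(Z)$.

Suppose that $\cA_j=L^\infty(Z)$. On $\cA_{j+1}$, the group $U_j$ commutes with
$U$ and with $D^t$, hence with $P^t$. By Lemma~\ref{L:UI} again, its orbits are
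precompact. So $\cA_{j+1}$ is spanned in $L^2$ by eigenfunctions of the abelian
group $U_j/U_{j+1}$. If $f$ and $f'$ have the same eigenvalue, then
$f\overline{f'}\in L^\infty(Z)$. The eigenspaces therefore have finite dimension.
They are $B$-invariant, so they lie in $L^\infty(Z)$. This completes the induction.

Since $U$ is nilpotent, $\cA=L^\infty(Z)$. Thus $P^s=\EE$ as an operator on
$L^\infty(X^\omega)$, for every $s>0$. By Lemma~\ref{L:UI}, the functions
$P(\cdot,q)$ are bounded up to a small error in $L^1$. Hence
$P^sP\approx\EE P\approx\EE$. Letting $s\to0$ in \eqref{e:approxid}, we obtain
$P\approx\EE$. This contradicts Lemma~\ref{L:critical}.
\end{proof}

\section{Additional Considerations}
One would like to know that every action in case (Lin) is algebraic. This cannot
hold in the smooth category, because of the blow-up construction of Katok and
Lewis~\cite{KL}. We do not prove it in the measurable category either. The
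argument above produces homogeneous structure only in a limit, and only along
directions on which another factor is isometric.

Two questions on the dimension also remain open here. Without property~(T), we do
not know the optimal bound in case (Lin): Theorem~\ref{T:A} gives $2n$, whilst
the algebraic examples suggest $\min(2^n,3n)$. For two Kazhdan factors, the
dimension $8$ is attained in case (Ism), and the dimension $9$ is attained in
case (Lin) by $(\RR^3\otimes\RR^3)/(\ZZ^3\otimes\ZZ^3)$. We have not excluded the
dimension $8$ in case (Lin).

\end{document}
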